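\documentclass[10pt,a4paper]{article}

\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Aa}{\mathcal{A}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Dd}{\mathcal{D}}
\newcommand{\Mm}{\mathcal{M}}
\newcommand{\dom}{\mathit{dom}}
\newcommand{\enc}{\mathit{enc}}
\newcommand{\err}{\mathit{err}}
\newcommand{\red}[1]{#1^{\triangledown}}
\newcommand{\view}[1]{{\downarrow}#1}
\newcommand{\node}[1]{\langle #1\rangle}
\newcommand{\e}{\varepsilon}

\title{Distributed synthesis is decidable exactly\\ for weakly chordal architectures}
\author{Claude}
\date{Autonomous unpublished manuscript}

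\begin{document}
\maketitle

\begin{abstract}
The distributed control problem asks for local controllers that make a
network of finite-state processes, synchronizing by rendez-vous,
satisfy a specification. It is known to be decidable for acyclic and
for tree-like architectures, and undecidable with six processes. We
classify all architectures: the problem is decidable if and only if the
dependence graph is weakly chordal, that is, if neither this graph nor
its complement has an induced cycle of length at least five.
Decidability holds for all specifications in monadic second-order logic
over traces, and undecidability holds already for termination. For
binary communication, the decidable architectures are those whose
$2$-connected components have at most four processes. In particular,
control is undecidable for a ring of five processes.
\end{abstract}

\section{Introduction}

A controller of a distributed system takes each decision at one
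process, from what this process happens to know. With causal memory,
processes that synchronize exchange all their knowledge, and for a long
time it seemed possible that this makes the synthesis of controllers
decidable. Gimbert~\cite{Gim22} showed that it does not. It remains to
find out which communication architectures admit an algorithm. This
paper answers that question.

We use the framework of Muscholl and Walukiewicz~\cite{MW14}, a
distributed version of supervisory control~\cite{RW89}. The plant and
the controller are Zielonka automata~\cite{Zie87} over the same
alphabet. The controller may block some local actions, and all maximal
runs that it allows have to be correct. The main theorem of~\cite{MW14}
says that the existence of such a controller is decidable when actions
are at most binary, the communication graph is acyclic, and every
process has its own $\omega$-regular specification.

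We put no bound on the number of participants of an action. An
architecture lists the sets of processes that can synchronize, and its
dependence graph joins two such sets when they intersect. We prove that
\emph{the control problem is decidable if and only if the dependence
graph is weakly chordal}. In the decidable case the specification can
be any monadic second-order (MSO) property of the partial order of a
run, and finite-state controllers always suffice. In the other case it
is already undecidable whether the plant can be made to terminate
correctly.

The strongest extension of~\cite{MW14} known to us is due to Lehaut,
Muscholl and Piterman~\cite{LMP26}. It covers tree-like architectures,
which correspond to chordal dependence graphs. Gastin, Lerman and
Zeitoun~\cite{GLZ04} treat cographs, for finite behaviors and with a
different, action-based, notion of control. Chordal graphs and cographs
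are proper subclasses of weakly chordal graphs. Gimbert~\cite{Gim17}
proves decidability of termination for decomposable games, which include
all games with four processes, while his undecidability
proof~\cite{Gim22} uses six. We close this gap: five processes are
undecidable, and four are decidable for all MSO specifications. A gap
between four and six players also appears in Hannibal's results on Petri
games~\cite{Han23}. The decidability result of~\cite{MTY05} restricts
the plant instead of the architecture, and is incomparable with ours. In
the synchronous setting of Pnueli and Rosner~\cite{PR90}, the decidable
architectures were classified by Finkbeiner and Schewe~\cite{FS05}.

Our algorithm builds on an idea from~\cite{GGMW13,MW14}: a leaf process
can be eliminated if its parent announces a summary of what the leaf
will do. We eliminate vertices of the dependence graph instead, and we
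let the announcement be made at a moment when the causal past has
several maximal events. Three such eliminations delete one edge of the
graph. The two-pair theorem for weakly chordal graphs~\cite{HHM89,SS95}
always provides an edge to which this applies.

Our lower bound follows~\cite{Gim22} in regarding a strategy as a
coloring of causal pasts, checked on pairs of concurrent events. The
grid used there is built from two concurrent groups of three processes.
We replace it by a sequence of growing rows, modeled on the tiling of
the hyperbolic plane by right-angled polygons. Simulating machines on
hyperbolic tilings goes back to Robinson~\cite{Rob78}, and Chalopin and
Chepoi~\cite{CC19} showed that a grid-free event structure can have an
undecidable MSO theory. Repeatedly subdivided paths of views also
underlie a recent undecidability result for two synchronous processes
with lossy links~\cite{BBF26}.

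\emph{Overview.} Section~\ref{sec:defs} defines the control problem and
states the classification. Section~\ref{sec:dec} proves decidability,
and Section~\ref{sec:undec} proves undecidability.

\section{Control for Zielonka automata}\label{sec:defs}

A \emph{distributed alphabet} over a finite set $\PP$ of processes is a
finite set $\Sigma$ of actions, each with a nonempty \emph{domain}
$\dom(a)\subseteq\PP$. Actions are either \emph{controllable} or
\emph{uncontrollable}. As in~\cite{MW14}, controllable actions are
\emph{local}: their domain is a singleton. A \emph{Zielonka automaton}
has a finite set of states $S_p$ and an initial state for each
process~$p$. For each action $a$ it has a partial transition function
$\delta_a$ from $\prod_{p\in\dom(a)}S_p$ to itself. Executing $a$
updates the states of the processes in $\dom(a)$ and no others.

\begin{definition}[Architecture]
An \emph{architecture} is a family $\Dd$ of nonempty subsets of $\PP$
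that contains all singletons. An alphabet is \emph{over $\Dd$} if all
its domains are in $\Dd$. The \emph{dependence graph} $G(\Dd)$ has the
vertex set $\Dd$, with an edge between any two distinct sets that
intersect.
\end{definition}

We need traces over an arbitrary finite graph $G$, whose vertices we
call \emph{sites}. We write $N(y)$ for the set of neighbors of a site
$y$, and $N[y]=N(y)\cup\{y\}$. Two sites are \emph{dependent} if they
are equal or adjacent. Each site has a finite alphabet. A \emph{trace}
is a finite or countable partial order of \emph{events}, each labeled by
a site and a letter of this site, such that:
\begin{itemize}
\item every event has finitely many predecessors;
\item events at dependent sites are comparable;
\item if $e$ is an immediate predecessor of $f$, then their sites are
dependent.
\end{itemize}
Traces are taken up to isomorphism. A word determines a trace, and two
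finite words determine the same trace iff they are equal up to
commutation of letters at independent sites. A \emph{prefix} is a
downward closed set of events. The \emph{view} of an event $e$ is the
prefix $\view e=\{f: f\le e\}$, and its \emph{strict past} is
$\view e\setminus\{e\}$. A trace is \emph{prime} if it has a greatest
event, its \emph{top}. For a set $A$ of sites, an \emph{$A$-event} is an
event with site in $A$. MSO formulas on traces refer to the order and to
the labels.

For an alphabet over $\Dd$ we use traces over $G(\Dd)$, the site of an
action being its domain. If $t$ is finite, $\partial_p(t)$ is the view
of the last event of process $p$, or the empty trace if there is none. A
\emph{run} of an automaton is a trace all of whose finite prefixes can
be executed. It is \emph{maximal} if it is not a proper prefix of a run.
Equivalently, no action can be added on processes that have only
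finitely many events. Every run is a prefix of a maximal one.

A \emph{specification} is an MSO sentence on traces. This includes the
local conditions of~\cite{MW14}, where each process $p$ must either stop
in a set $T_p$ of terminal states or perform an infinite sequence of
transitions from an $\omega$-regular set $\Omega_p$. Indeed, the states
along a run are MSO-definable. If all $\Omega_p$ are empty, we speak of
a \emph{termination condition}.

\begin{definition}[Control problem]
A \emph{controller} is a Zielonka automaton whose transition functions
on uncontrollable actions are total. A controller $\Cc$ is
\emph{correct} for a plant $\Aa$ and a specification if all maximal runs
of the synchronized product $\Aa\times\Cc$ satisfy the specification.
The \emph{control problem for $\Dd$} is to decide, given an alphabet
over $\Dd$, a plant and a specification, whether a correct controller
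exists.
\end{definition}

More generally, a \emph{strategy} $\sigma$ gives for each process $p$ a
set $\sigma_p(\partial_p(t))$ of controllable actions that $p$ allows
after $t$. A \emph{$\sigma$-run} is a run of the plant in which every
controllable event is allowed. The strategy is correct if all maximal
$\sigma$-runs satisfy the specification. Every controller defines a
strategy, since the state of $p$ after $t$ depends only on
$\partial_p(t)$.

A \emph{hole} of a graph is an induced cycle of length at least five,
and an \emph{antihole} is an induced subgraph that is a hole in the
complement. A graph is \emph{weakly chordal} if it has neither.

\begin{theorem}\label{thm:main}
Let $\Dd$ be an architecture.
\begin{enumerate}
\item If $G(\Dd)$ is weakly chordal, then the control problem for $\Dd$
is decidable, by an algorithm that is uniform in $\Dd$. If there is a
correct strategy, then there is a correct controller, and one can be
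computed.
\item Otherwise the control problem for $\Dd$ is undecidable, already
for termination conditions. So is the existence of a correct strategy.
\end{enumerate}
\end{theorem}

For the two corollaries below, recall that a vertex is \emph{simplicial}
if its neighbors form a clique. Singletons are simplicial in $G(\Dd)$. A
hole or antihole has no simplicial vertex, and no clique whose removal
disconnects it.

\begin{corollary}\label{cor:four}
The control problem is decidable for every architecture with at most
four processes. It is undecidable for a ring of five processes.
\end{corollary}

\begin{proof}
Each domain in a hole or antihole has at least two elements, and is
disjoint from at least two other such domains. This is impossible with
four processes. The five edges of a ring form a hole.
\end{proof}

\begin{corollary}\label{cor:binary}
Let $\Dd$ consist of the singletons and the edges of a communication
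graph $H$. The control problem for $\Dd$ is decidable iff every
$2$-connected subgraph of $H$ has at most four vertices.
\end{corollary}

\begin{proof}
Take a longest cycle in a $2$-connected subgraph with at least five
vertices. If its length is at least five, its edges form a hole in
$G(\Dd)$. Otherwise some vertex lies outside it, and some path through
this vertex meets the cycle exactly in its two ends. As the cycle is a
longest one, it has length four, the ends are opposite, and the path has
length two. This gives a copy of $K_{2,3}$, whose six edges form an
antihole.

Conversely, a hole or antihole of $G(\Dd)$ is a set of edges of $H$
forming a connected subgraph. Suppose this subgraph has a cut vertex
$q$. Then either some edge at $q$ is pendant, hence simplicial, or the
edges at $q$ form a clique that disconnects the hole or antihole. So the
subgraph is $2$-connected. It has at least five vertices by the proof of
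Corollary~\ref{cor:four}.
\end{proof}

\begin{example}
Suppose that each client communicates with each of two servers. With two
clients the control problem is decidable, and with three it is not. It
is decidable for any network obtained by gluing fully connected groups
of four processes at single processes, in a tree-like way.
\end{example}

We end the section with the classical results that we use. All of them
are effective. A set of finite traces is \emph{regular} if the words
that represent its members form a regular language. MSO-definable sets
of finite traces are regular, because the order of a trace is definable
in every word representing it.

\begin{description}
\item[(BL)] It is decidable whether a given $\omega$-regular condition
on sequences of input--output pairs can be enforced by a sequential
strategy. If it can, then a finite-state strategy does so~\cite{BL69}.
\item[(Z)] Given regular sets $K_1,\dots,K_m$ of traces, there is a
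Zielonka automaton with total transition functions in which the state of
each process $p$ after $t$ determines which of the $K_i$ contain
$\partial_p(t)$. This is Zielonka's theorem in the form given by
asynchronous mappings~\cite{Zie87,CMZ93}.
\item[(O)] Suppose that, for each loop of a finite word automaton, the
sites of the letters on the loop induce a connected graph. Then the
traces of the accepted words form a regular set~\cite{Och85,MP99}.
\item[(S)] For every MSO sentence $\varphi$ there are $r\ge2$ and an MSO
sentence $\varphi^\circ$ with the following property. Substitute
nonempty words for some elements of a labeled partial order. The result
satisfies $\varphi$ iff the original order satisfies $\varphi^\circ$
when each of these elements is labeled by the MSO theory of quantifier
rank $r$ of its word. This is a case of Shelah's composition
theorem~\cite{She75}; see also~\cite{BCL08}.
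\end{description}

\section{Decidability for weakly chordal architectures}\label{sec:dec}

In this section we prove Theorem~\ref{thm:main}(1). We first restate the
control problem as a game on a graph. We then show that certain sites
can be removed from the graph, by summarizing what happens at them. The
proof ends with an induction on the number of edges.

\subsection{Trace games}

A \emph{game} $\Gamma$ on a graph $G$ has, for each site $v$, a finite
input alphabet $I_v$ and a finite nonempty output alphabet $O_v$.
\emph{Input traces} use the alphabets $I_v$, and \emph{plays} use the
alphabets $I_v\times O_v$. The game also has an MSO sentence $\varphi$
on plays.

A \emph{strategy} $\sigma$ in $\Gamma$ maps every prime input trace with
top at $v$ to an element of $O_v$. It turns an input trace $t$ into a
play $\sigma(t)$, by giving each event $e$ the output $\sigma(\view e)$.
It is \emph{winning} if $\sigma(t)\models\varphi$ for all finite and
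infinite $t$. It is \emph{definable} if the preimage of every output is
MSO-definable.

\begin{definition}[Solvable graph]
A graph is \emph{solvable} if there is an algorithm that decides whether
a given game on it has a winning strategy, and in that case computes a
definable winning strategy.
\end{definition}

The graph without sites is solvable. Induced subgraphs of solvable
graphs are solvable, since input alphabets may be empty.

\begin{lemma}\label{lem:games}
If $G(\Dd)$ is solvable, then the control problem for $\Dd$ is
decidable, and a correct controller can be computed whenever a correct
strategy exists.
\end{lemma}

\begin{proof}
There are finitely many choices for the sets of actions that the
processes allow initially. For each choice we define a game. The inputs
at a site $D$ are the actions with domain $D$. An output at $D$ gives,
for each $p\in D$, the set of controllable actions that $p$ allows until
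its next event. The winning condition says that if the input is a
maximal run of the plant under these decisions, then it satisfies the
specification. This is an MSO property. Winning strategies of these
games are exactly the correct strategies for the plant.

Given a definable winning strategy $\sigma$, we get from (Z) an
automaton in which the state of $p$ determines
$\sigma_p(\partial_p(t))$. Deleting its transitions on forbidden
controllable actions gives a correct controller.
\end{proof}

\begin{remark}
The same games describe the model of~\cite{Gim17,Gim22}, where a shared
action may be controllable and needs the consent of each participant. So
the classification holds for strategies in that model as well.
\end{remark}

\subsection{Menu strategies}\label{sec:menu}

Fix a game $\Gamma$ on $G$ and a site $y$ with $I_y\neq\emptyset$.
Events at other sites are called \emph{ordinary}. A \emph{block} is a
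maximal sequence of $y$-events, each an immediate predecessor of the
next. If $f,f'$ are consecutive in a block, then $f$ is the only
immediate predecessor of $f'$, because any other would be comparable
with $f$. Likewise $f'$ is the only immediate successor of $f$. Hence an
event outside a block is below all of it, above all of it, or
incomparable with all of it. No event is above an infinite block.

Take $r$ and $\varphi^\circ$ from (S). The \emph{type} of a nonempty
finite or infinite word over $I_y\times O_y$ is its MSO theory of rank
$r$. The set $\Theta$ of types is finite and computable, and a type
tells whether its words are finite. To \emph{collapse} a play is to
replace each block by one event labeled by its type. A play satisfies
$\varphi$ iff its collapse satisfies $\varphi^\circ$.

A \emph{collapsed trace} is a trace with the alphabet $\Theta$ at $y$
and the input alphabets at the other sites, in which no $y$-event is an
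immediate predecessor of another, and any $y$-event of infinite type is
maximal.

A \emph{menu} is a set $M\subseteq\Theta$ for which there is a
sequential strategy $h:I_y^+\to O_y$ such that all nonempty finite or
infinite words produced by $h$ have their types in $M$. By (BL) we can
compute the set of menus, and a finite-state strategy $h_M$ for each
menu $M$.

\begin{definition}[Menu strategy]
There are two kinds of \emph{positions}, which we regard as disjoint.
An \emph{ordinary position} is a prime collapsed trace with an ordinary
top. A \emph{$y$-position} is a finite, possibly empty, collapsed trace
whose maximal events are all $N(y)$-events.

A \emph{menu strategy} $\tau$ maps each ordinary position to an output
of its top site, and each $y$-position to a menu. A collapsed trace is
\emph{legal} if the type of each of its $y$-events belongs to $\tau(w)$,
where $w$ is the strict past of the event. We call $\tau$ \emph{winning}
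if every legal trace satisfies $\varphi^\circ$ when each ordinary event
$e$ is given the output $\tau(\view e)$.
\end{definition}

\begin{lemma}\label{lem:menu}
The game $\Gamma$ has a winning strategy iff it has a winning menu
strategy. From a definable winning menu strategy one can compute a
definable winning strategy.
\end{lemma}

\begin{proof}
Let $\sigma$ be winning. By induction on size we define $\tau$, together
with an \emph{expansion} $\hat c$ of every legal trace $c$. For a legal
$y$-position $w$, consider the sequential strategy
$\xi\mapsto\sigma(\hat w\xi)$ on $I_y^+$. Let $\tau(w)$ be the set of
types of the words that it produces. For each $\theta\in\tau(w)$ fix an
input word $\xi(w,\theta)$ on which it produces a word of type $\theta$.
The input trace $\hat c$ is obtained from $c$ by substituting
$\xi(w,\theta)$ for each $y$-event with strict past $w$ and type
$\theta$. On a legal ordinary position $c$ put $\tau(c)=\sigma(\hat c)$.
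On illegal positions $\tau$ is arbitrary. For every legal $c$, the
collapse of $\sigma(\hat c)$ is $c$ with the outputs of $\tau$. So
$\tau$ is winning.

Conversely, let $\tau$ be winning. We assign outputs to an input trace
by induction along its order. For a block, collapse the strict past of
its first event, which already has outputs. After forgetting the outputs
of ordinary events this is a $y$-position $w$, and we use $h_{\tau(w)}$
throughout the block. For an ordinary event $e$, collapse $\view e$ in
the same way and use the output given by $\tau$. Each output depends
only on the view of its event, so we have defined a strategy. Each of
its plays collapses to a legal trace with the outputs of $\tau$, so it
is winning.

If $\tau$ is definable, a formula can guess the outputs on a prime trace
and verify the two rules above. Indeed, collapsing is an MSO
interpretation and the $h_M$ are finite-state.
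\end{proof}

\subsection{The reduced game $\red\Gamma$}\label{sec:reduced}

We want to remove $y$ and to have its menus announced at other sites.
An announcement must be made with exactly the knowledge that the block
would have had, and it must not reveal anything to the remaining events.
The following condition makes this possible.

\begin{definition}[Removable site]
A site $y$ is \emph{removable} if $N(y)$ has a partition into nonempty
\emph{classes} $A_1,\dots,A_k$, with $k\ge0$, such that:
\begin{enumerate}
\item any two sites from different classes are adjacent;
\item each class $A_i$ has a \emph{host}, that is, a site $x_i\ne y$
with
\[
A_i\subseteq N[x_i]\subseteq A_i\cup B_i,
\]
where $B_i$ is the set of sites outside $A_i$ that are adjacent to all
sites of $A_i$.
\end{enumerate}
\end{definition}

Note that $B_i$ contains $y$ and all classes other than $A_i$. Hosts
need not be distinct. A class with a single site is its own host.

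\begin{theorem}\label{thm:remove}
If $y$ is removable in $G$ and $G-y$ is solvable, then $G$ is solvable.
\end{theorem}

A game with $I_y=\emptyset$ is already a game on $G-y$, so we can use
the notation of Section~\ref{sec:menu}. Let $c$ be a collapsed trace.
For a $B_i$-event $g$, let $w_i(g)$ be the downward closure of the set
of $A_i$-events below $g$. If $w=w_i(g)$ is nonempty, we call it a
\emph{cut of class $i$}, and we call $g$ a \emph{witness} of $w$. The
maximal events of $w$ are $A_i$-events, so a cut determines its class. A
witness is strictly above all events of its cut.

Suppose that a $y$-event has a nonempty strict past $w$. The maximal
events of $w$ are pairwise incomparable $N(y)$-events, so their sites
lie in one class. Therefore $w$ is a cut, witnessed by the $y$-event.

\begin{lemma}\label{lem:cuts}
Let $w$ be a cut of class $i$. If $e\notin w$ is an
$(A_i\cup B_i)$-event, then $\view e$ contains a witness of $w$. Of any
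two distinct cuts, one contains a witness of the other.
\end{lemma}

\begin{proof}
Let $g$ be a witness of $w$. If $e$ is an $A_i$-event, then it is
comparable with $g$, and $e>g$ because $e\notin w$. If $e$ is a
$B_i$-event, then it is comparable with all maximal events of $w$, and
so is above them. Thus $w\subseteq w_i(e)$. If equality holds, $e$ is a
witness. If not, some $A_i$-event outside $w$ is below $e$, and this
event is above $g$.

For the second claim take cuts $w'\not\subseteq w$. Some maximal event
of $w'$ is outside $w$, and its site is in
$N(y)\subseteq A_i\cup B_i$. Apply the first claim to this event.
\end{proof}

For each cut $w$ of class $i$ we add to $c$ a new event $\alpha_w$ at
site $x_i$, called a \emph{request}. We place it above $w$ and below all
witnesses of $w$. Explicitly, for an event $e$ of $c$:
\begin{align*}
e<\alpha_w&\iff e\in w,\\
\alpha_w<e&\iff \view e\text{ contains a witness of }w,\\
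\alpha_w<\alpha_{w'}&\iff w'\text{ contains a witness of }w.
\end{align*}
Since witnesses are strictly above their cuts, this defines a partial
order $c^*$ that agrees with $c$ on the old events. By
Lemma~\ref{lem:cuts} and $N[x_i]\subseteq A_i\cup B_i$, any two events
of $c^*$ at dependent sites are comparable.

\begin{definition}[Encoding]
The trace $\enc(c)$ over $G-y$ consists of the ordinary events of $c$
and the requests. Its order is generated by the pairs $e<e'$ of $c^*$
where $e,e'$ are two such events at dependent sites. A request is
labeled by a new input letter. An ordinary event keeps its input. If it
is an immediate successor in $c$ of a $y$-event of type $\theta$, it
also receives the \emph{mark} $\theta$.
\end{definition}

\begin{lemma}\label{lem:enc}
Let $c$ be a collapsed trace.
\begin{enumerate}
\item Ordinary events are ordered in the same way in $c$ and in
$\enc(c)$. The ordinary events below $\alpha_w$ in $\enc(c)$ are those
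of $w$.
\item If $c_0$ is a prefix of $c$, then $\enc(c_0)$ is a prefix of
$\enc(c)$.
\item The trace $c$ is determined by the ordinary events of $\enc(c)$,
with their order and labels, together with the type of the maximal
$y$-event of $c$ if there is one.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The order of $\enc(c)$ is contained in that of $c^*$. For the
converse, follow a chain of immediate successors in $c$. Steps between
ordinary events are kept in $\enc(c)$. It remains to consider two steps
$e<f<e'$ through a $y$-event $f$. Say that $e$ is an $A_i$-event and
$e'$ is an $A_j$-event. If $i\neq j$, their sites are adjacent. If
$i=j$, the strict past $w$ of $f$ is a cut of class $i$, and
$e<\alpha_w<e'$ in $c^*$. Both inequalities are kept, as
$A_i\subseteq N[x_i]$. For the same reason, $\alpha_w$ stays above all
maximal events of $w$, for every cut $w$.

(2) The cuts of $c_0$ are the cuts of $c$ with a witness in $c_0$. So
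$c_0^*$ is downward closed in $c^*$ and carries the induced order. The
mark of an event depends only on its view in $c$.

(3) The immediate successors of a $y$-event are pairwise incomparable
$N(y)$-events. If $f<f'$ are $y$-events, every immediate successor of
$f$ is comparable with $f'$, hence below it. So the marked events split
into \emph{groups}, two of them being in the same group iff they are
equal or incomparable. The groups correspond to the non-maximal
$y$-events, and the marks give the types of these events. A $y$-event
$f$ is below an ordinary event $e$ iff $\view e$ meets the group of $f$;
for a maximal $f$ this never happens. It is above $e$ iff $e\le g$ for
some $N(y)$-event $g$ that is not above $f$. The order between
$y$-events follows by transitivity.
\end{proof}

For each menu $M_0$ we now define a game $\red\Gamma(M_0)$ on $G-y$. Its
inputs are the labels used in encodings. An output at a site $v$ is a
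pair consisting of an element of $O_v$ and a menu. The winning condition
requires the following of every collapsed trace $c$ such that $\enc(c)$
is the input of the play.
\begin{quote}
Suppose that the type of every $y$-event of $c$, with strict past $w$,
belongs to the menu output at $\alpha_w$, or to $M_0$ if $w$ is empty.
Then $c$ satisfies $\varphi^\circ$ when its ordinary events are given
the first components of their outputs in the play.
\end{quote}
In particular, a play whose input is not an encoding is winning.

This condition is expressible in MSO. The proof of
Lemma~\ref{lem:enc}(3) interprets the finitely many candidates for $c$
inside the play: represent each group by its member with the least site,
in a fixed order of sites, and treat the possible maximal $y$-event by a
finite case distinction. The cuts of a candidate are definable sets. A
formula can thus match each request with the cut whose ordinary events
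are those below the request. It can then check that $c$ is collapsed,
that the matching is a bijection, and that the order and the labels are
those of $\enc(c)$.

\subsection{Proof of Theorem~\ref{thm:remove}: between $\Gamma$ and $\red\Gamma$}

We map every nonempty position $w$ to a prime input trace $\rho(w)$ of
the reduced games. If $w$ is ordinary, $\rho(w)$ is the view of its top
in $\enc(w)$. If $w$ is a $y$-position, we append to it a $y$-event $f$
and let $\rho(w)$ be the view of $\alpha_w$ in $\enc(wf)$. The type of
$f$ does not matter here, as $f$ has no successors to mark.

\begin{lemma}\label{lem:rho}
The map $\rho$ is injective. In every collapsed trace $c$, an ordinary
event $e$ has the view $\rho(\view e)$ in $\enc(c)$. If a $y$-event of
$c$ has a nonempty strict past $w$, then $\alpha_w$ has the view
$\rho(w)$ in $\enc(c)$.
\end{lemma}

\begin{proof}
The top of $\rho(w)$ shows the kind of the position $w$. By
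Lemma~\ref{lem:enc}(1), $\rho(w)$ contains exactly the ordinary events
of $w$, with their order and marks. A position has no maximal $y$-event,
so Lemma~\ref{lem:enc}(3) recovers $w$. The other two claims follow from
Lemma~\ref{lem:enc}(2), applied to the view of $e$ and to the view of
the $y$-event.
\end{proof}

A strategy $\red\sigma$ in $\red\Gamma(M_0)$ defines a menu strategy
$\tau$. On the empty position its value is $M_0$. On any other position
$w$ it is the appropriate component of $\red\sigma(\rho(w))$. By
Lemma~\ref{lem:rho}, the requirement that the winning condition makes
about $c$ on the play $\red\sigma(\enc(c))$ says exactly this: if $c$ is
legal for $\tau$, then $c$ with the outputs of $\tau$ satisfies
$\varphi^\circ$. Hence $\red\sigma$ is winning iff $\tau$ is.

Since $\rho$ is injective, every menu strategy arises in this way from
some $M_0$ and some $\red\sigma$. By Lemma~\ref{lem:menu}, $\Gamma$ has
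a winning strategy iff one of the finitely many games $\red\Gamma(M_0)$
has one.

Finally, suppose that $\red\sigma$ is definable. By
Lemma~\ref{lem:cuts}, distinct cuts have no maximal event in common. So
a request $\alpha_w$ can be represented by a second copy of the maximal
event of $w$ with the least site, which makes $\rho$ an MSO
transduction. Thus $\tau$ is definable, and Lemma~\ref{lem:menu} gives a
definable winning strategy in $\Gamma$. This proves
Theorem~\ref{thm:remove}.\qed

\subsection{Proof of Theorem~\ref{thm:main}(1): deleting an edge}

We do not look for a removable site in the given graph. Instead we first
add unused sites that serve as hosts.

\begin{lemma}\label{lem:edge}
Let $uv$ be an edge of $G$. Suppose that
$(N(u)\cup N(v))\setminus\{u,v\}$ is the disjoint union of sets
$P\subseteq N(u)$ and $Q\subseteq N(v)$, and that every site of $P$ is
adjacent to every site of $Q$. If the graph $G-uv$ obtained by deleting
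this edge is solvable, then so is $G$.
\end{lemma}

\begin{proof}
Let $Q_u=Q\cap N(u)$ and $P_v=P\cap N(v)$. Extend $G$ by three sites
$u',v',z$ with
\[
N(u')=P\cup Q_u,\qquad N(v')=Q\cup P_v,\qquad N(z)=P\cup Q\cup\{v\}.
\]
It suffices to show that the extended graph is solvable. We remove $u$,
$v$ and $z$, in this order, using the following classes and hosts. Empty
classes are omitted.
\begin{center}
\begin{tabular}{c|l|l}
removed site & classes of its current neighborhood & respective hosts\\
\hline
$u$ & $P\cup\{v\}$,\quad $Q_u$ & $z$,\quad $u'$\\
$v$ & $Q$,\quad $P_v$,\quad $\{z\}$ & $v'$,\quad $v'$,\quad $z$\\
$z$ & $P$,\quad $Q$ & $u'$,\quad $v'$
\end{tabular}
\end{center}
In each line, sites from different classes are adjacent. The neighbors
of $z$ outside $P\cup\{v\}$ form $Q$, and they are adjacent to all of
$P\cup\{v\}$. The neighborhoods of $u'$ and of $v'$ each consist of a
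part of $P$ and a part of $Q$, so these sites are hosts for both parts.
Thus each site is removable when its turn comes. The remaining graph is
$G-uv$, with $u',v'$ in the roles of $u,v$. We conclude by three
applications of Theorem~\ref{thm:remove}.
\end{proof}

A \emph{two-pair} in a graph is a pair of non-adjacent vertices such
that every induced path between them has exactly two edges. We use two
results. Every weakly chordal graph that is not complete has a
two-pair~\cite{HHM89}. Adding an edge between the vertices of a two-pair
keeps the graph weakly chordal~\cite{SS95}.

We show that every weakly chordal graph $G$ is solvable, by induction on
the number of edges. If there are no edges, all sites are removable with
$k=0$, and we reach the graph without sites.

Otherwise the complement $\bar G$ is weakly chordal and not complete.
Let $\{u,v\}$ be a two-pair of $\bar G$. Then $uv$ is an edge of $G$,
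and $G-uv$ is weakly chordal. Delete from $\bar G$ the common neighbors
of $u$ and $v$. The vertices that remain are those of $N(u)\cup N(v)$,
with neighborhoods taken in $G$. Now $u$ and $v$ lie in different
components, since a shortest path between them would be induced and have
at least three edges. Let $Q$ be the component of $u$, without $u$
itself, and let $P$ consist of the other remaining vertices except $v$.
In $\bar G$ there is no edge between $Q\cup\{u\}$ and $P\cup\{v\}$. So
$P$ and $Q$ satisfy the hypothesis of Lemma~\ref{lem:edge}, and $G$ is
solvable.

All steps are effective in $G$. Together with Lemma~\ref{lem:games},
this proves Theorem~\ref{thm:main}(1).\qed

\section{Undecidability for all other architectures}\label{sec:undec}

In this section we prove Theorem~\ref{thm:main}(2), by a reduction from
the halting problem. We arrange certain prime traces in rows, on which a
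strategy has to write successive configurations of a Turing machine. The
environment can check any local constraint, and the strategy has to obey
all of them because it does not know which one is being checked.

Suppose that $G(\Dd)$ is not weakly chordal. Then there are $n\geq5$
and, for each $c\in\ZZ_n$, a path $D_c^1,\dots,D_c^{m_c}$ in $G(\Dd)$,
such that the sets $U_c=\bigcup_jD_c^j$ satisfy
\begin{equation}\label{eq:anti}
U_c\cap U_{c'}=\emptyset\iff c'=c\pm1 .
\end{equation}
For an antihole, take its vertices as paths with one vertex each. For a
hole, take four consecutive vertices as four such paths, and the rest of
the hole as a fifth path. This works because the five-cycle is
isomorphic to its complement.

Until Section~\ref{sec:plant} we work with traces over the letters
$\ZZ_n$, where two letters commute iff they differ by $\pm1$.

\subsection{Rows}

For a finite trace $t$ and a letter $c$, let $\node{t,c}$ be the view of
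the last event of $tc$. We have
\begin{equation}\label{eq:same}
\node{td,c}=\node{t,c}\qquad\text{if }d=c\pm1 .
\end{equation}
A \emph{row} is a finite sequence of prime traces, called \emph{nodes},
with a \emph{link} between any two consecutive ones. A link has the form
$(t;c,c+\e)$ with $\e=\pm1$. It joins the node $\node{t,c}$ on its left
to the node $\node{t,c+\e}$ on its right. We call $t$ its \emph{base}
and $\e$ its \emph{direction}.

Each node comes with a letter $c$, a sign $\e$ and two bases $t_L,t_R$.
It equals both $\node{t_L,c}$ and $\node{t_R,c}$, and it is of one of
two kinds.
\begin{itemize}
\item A \emph{straight} node has $t_L=t_R=t$. Its left link, if any, is
$(t;c-\e,c)$. Its right link, if any, is $(t;c,c+\e)$.
\item A \emph{turn} has the left link $(t_L;c+\e,c)$ and the right link
$(t_R;c,c+\e)$. Moreover $\{t_L,t_R\}=\{t,\,t(c-\e)\}$ for some $t$.
\end{itemize}
In words, at a turn the direction reverses, and the two bases differ by
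the letter that would have come next without the reversal.

The \emph{arc} $t[a,a+\e,\dots,b]$ is the sequence of nodes
$\node{t,a},\node{t,a+\e},\dots,\node{t,b}$, with pairwise distinct
letters, joined by links with base $t$.

Row $1$ is a single straight node with empty base, letter $0$ and sign
$1$. Row $k+1$ is obtained by replacing the nodes and links of row $k$
as follows, where brackets enclose the letters of an arc:
\begin{align*}
\text{link }(t;c,c+\e)&\ \longmapsto\ tc(c+\e)\,[c+2\e,c+3\e,\dots,c-\e],\\
\text{straight node}&\ \longmapsto\ tc\,[c-2\e,c-3\e,\dots,c+2\e],\\
\text{turn}&\ \longmapsto\ t_Lc\,[c+2\e,c+3\e,\dots,c-2\e]\\
&\qquad\ \text{followed by }\ t_Rc\,[c-2\e,c-3\e,\dots,c+2\e].
\end{align*}
Every arc has at least $n-3\ge2$ nodes. We glue the last node of each
arc to the first node of the next one. By~\eqref{eq:same} the glued
nodes are equal, and they are turns. There are three cases to check.
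\begin{itemize}
\item Between a node and its right link $(t_R;c,c+\e)$, the common
letter is $c+2\e$. The direction changes from $-\e$ to $\e$, and the
bases are $t_Rc$ and $t_Rc(c+\e)$.
\item Between a link $(t_L;c-\eta,c)$ and the node on its right, we have
$\eta=\e$ for a straight node and $\eta=-\e$ for a turn. The common
letter is $c-2\eta$. The direction changes from $\eta$ to $-\eta$, and
the bases are $t_Lc(c-\eta)$ and $t_Lc$.
\item Between the two arcs of a turn, the common letter is $c-2\e$. The
direction changes from $\e$ to $-\e$, and the bases are $tc$ and
$tc(c-\e)$, in some order.
\end{itemize}
All other nodes are straight, with the base and direction of their arc.
So row $k+1$ is indeed a row.

The nodes on the arcs that replace a node are its \emph{children}. The
inner nodes of the arc that replaces a link are the children of that
link. Every node has at least two children, and the leftmost is its
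\emph{first child}. The \emph{height} of an event is the number of
events in a longest chain ending in it.

\begin{lemma}\label{lem:rows}
For every $k\geq 1$ the following hold.
\begin{enumerate}
\item The view of each event of a base in row $k$ is a node of an
earlier row.
\item The tops of the nodes of row $k$ have height $k$, and these nodes
are pairwise distinct traces.
\item No top of a node of row $k$ has an immediate predecessor with the
same letter.
\end{enumerate}
\end{lemma}

\begin{proof}
The claims hold for $k=1$. Assume them up to $k$. A base in row $k+1$
extends a base in row $k$ by the tops of one or two nodes of row $k$.
This gives (1). It also shows that these tops are the only events of
height $k$ in the new base, and that there are no higher ones.

A child of a node with letter $c$ has the form $\node{tc,b}$ with
$b\notin\{c-1,c,c+1\}$. A child of a link $(t;c,c')$ has the form
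$\node{tcc',b}$, where $b$ differs from $c$ and $c'$ and commutes with
neither. In both cases the top has height $k+1$. The displayed
occurrence of $c$ separates the top from all earlier occurrences of $b$,
which gives (3).

A child of a node contains exactly one event of height $k$, whose view
is that node. A child of a link contains exactly two, whose views are
the ends of the link. So the trace of a child determines its parent.
Distinct children of one parent have different letters, unless they lie
on the two arcs of a turn. In that case they are $\node{tc,b}$ and
$\node{t(c-\e)c,b}$ with $b\notin\{c,c-2\e\}$. Then $b$ does not commute
with $c-\e$, so the two traces have different numbers of occurrences of
$c-\e$. This gives (2).
\end{proof}

\subsection{Tests}

Let $\Mm$ be a deterministic Turing machine, started on a blank one-way
infinite tape. We write its $k$-th configuration as a word $C_k$ of
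length $k$, with the state attached to the scanned symbol. Let $C_0$ be
the empty word.

A standard construction gives a finite transducer for the steps of
$\Mm$. Each of its transitions reads at most one letter and writes at
most one letter. It is the disjoint union of a \emph{running} part and a
\emph{stopping} part, and every state has an \emph{idle} loop that
neither reads nor writes. It has the following properties.
\begin{itemize}
\item If $C_k$ is not halting, then every accepting computation that
reads $C_k$ lies in the running part and writes $C_{k+1}$. One such
computation consists of $k$ transitions that read and write a letter,
followed by one transition that only writes.
\item If $C_k$ is halting, then some accepting computation in the
stopping part reads $C_k$, one letter per transition.
\end{itemize}
The running part checks windows of three cells and appends a cell. The
stopping part looks for a halting state.

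A \emph{labeling} $\lambda$ assigns a transition to every node. A node
is \emph{running} if its label is in the running part. We consider three
constraints.
\begin{description}
\item[(L1)] The label of the first node of a row starts in an initial
state, and that of the last node ends in a final state. A node that is
not the first child of a node reads nothing.
\item[(L2)] The label at the left end of a link ends in the state in
which the label at the right end starts.
\item[(L3)] The first child of a node reads what this node writes.
\end{description}

The replacement rules give each base as a word. For a node we use the
shorter of its bases, written $t$, and we write the longer base of a
turn as $t(c-\e)$. A \emph{test} is one of the following words, with a
transition attached to each letter:
\begin{enumerate}
\item $tc$, for a node with letter $c$;
\item $tcc'$, for a link $(t;c,c')$;
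\item $t_Lcb$, for a node with letter $c$ whose first child has letter
$b$.
\end{enumerate}
We require all attached transitions to be running, except possibly the
last one, or the last two in case 2. A test of the $j$-th form is
\emph{failing} if the transitions attached to the nodes concerned
violate (L$j$).

By Lemma~\ref{lem:rows}, the view of every event in a test is a node,
once we forget the attached transitions. The test \emph{agrees} with
$\lambda$ if each event carries the label of this node. In a test, every
event that has a successor carries a running transition.

\begin{lemma}\label{lem:tests}
If $\Mm$ halts, then some labeling has only finitely many running nodes
and agrees with no failing test. If $\Mm$ does not halt and a labeling
agrees with no failing test, then all nodes are running.
\end{lemma}

\begin{proof}
Let $C_m$ be halting. For $k\le m$ we label row $k$ by the computation
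described above that reads $C_{k-1}$ and writes $C_k$. Its reading
transitions go to the first children of the nodes that write in row
$k-1$. Its last transition goes to the last node of the row, which is
not a first child. All other nodes get idle loops. We label row $m+1$ in
the same way by a stopping computation on $C_m$, and all later nodes by
arbitrary stopping transitions. This is well defined, since all nodes
are distinct. The constraints hold in rows $1,\dots,m+1$. In a test that
agrees with this labeling, an event of height $m+1$ is not running, and
so has no successor. Hence the test concerns only these rows, and is not
failing.

For the second claim we show by induction that row $k$ is running and
writes $C_k$. Suppose this holds for all earlier rows. By
Lemma~\ref{lem:rows}(1), every constraint on the nodes of row $k$ is
checked by a test that agrees with the labeling. By (L1) and (L2), row
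$k$ is an accepting computation. By (L1) and (L3), it reads $C_{k-1}$.
As $C_{k-1}$ is not halting, the row is running and writes $C_k$.
\end{proof}

\begin{lemma}\label{lem:regular}
The tests, and also the failing tests, are accepted by a computable
finite automaton in which the letters of every loop form a connected set
in the dependence graph on $\ZZ_n$.
\end{lemma}

\begin{proof}
The \emph{shape} of a link is its pair of letters. The shape of a node
records its letter, sign and kind, and which base is the shorter. It
also records whether the node is first in its row, last in its row, or
the first child of a node. Each node or link of row $k+1$ is produced by
one node or link of row $k$, a node being produced by its parent. Its
base extends the base of the producer by one or two letters. These
letters and the new shape depend only on the shape of the producer and
on the position within its arcs. So a finite automaton with shapes as
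states generates the bases, and it extends directly to automata for the
tests and the failing tests. We remove their useless states.

Let $u$ label a loop. Then $uu$ is a factor of a test. If the letters of
$u$ are not connected, they split into two nonempty sets that commute
with each other. The commutation graph is a cycle of length at least
five and contains no four-cycle, so one of the two sets is a single
letter $c$. Of two successive occurrences of $c$ in $uu$, the first is
then an immediate predecessor of the second. This contradicts
Lemma~\ref{lem:rows}(3).
\end{proof}

\subsection{The plant $\Aa_\Mm$}\label{sec:plant}

For each $c\in\ZZ_n$ and $j\le m_c$ we take an uncontrollable action
$a_c^j$ with domain $D_c^j$, and we write $a_c$ for $a_c^{m_c}$. We fix
a process $p_c\in D_c^{m_c}$. For each transition $\delta$ of the
transducer, $p_c$ gets a controllable local action $o_{c,\delta}$,
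called a \emph{choice}. The letter $c$ with attached transition $\delta$
is coded by
\[
\kappa(c,\delta)=a_c^1\cdots a_c^{m_c-1}\;a_c\;o_{c,\delta}\;
a_c^{m_c-1}\cdots a_c^1 .
\]
By~\eqref{eq:anti}, codes of commuting letters commute, so $\kappa$
extends to traces. Within a code, every process of $U_c$ has an event at
or below $a_c$, and an event at or above $a_c$. Together
with~\eqref{eq:anti} this gives:
\begin{quote}
$(*)$\quad The occurrences of the actions $a_c$ in $\kappa(x)$ are
ordered exactly as the corresponding events of $x$. The view of such an
occurrence depends only on the view of the corresponding event and on
the transitions attached to the predecessors of that event.
\end{quote}
For the second statement, note that $\kappa$ maps prefixes to prefixes.

The domains $D_c^j$ induce a connected subgraph of $G(\Dd)$. Choose a
walk in it that visits all of them. Let $\zeta$ be a word of new,
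pairwise distinct, uncontrollable actions whose domains follow this
walk, and call its last action $\err$. In $\kappa(x)\zeta$, the event
$\err$ is above all others.

Let $K$ be the set of prefixes of the traces $\kappa(x)$ for tests $x$,
and of the traces $\kappa(x)\zeta$ for failing tests $x$. Substitute
codes for letters in the automata of Lemma~\ref{lem:regular}. Loops
remain connected, by~\eqref{eq:anti}. By (O), and because regular sets
are closed under taking prefixes, $K$ is regular.

The plant $\Aa_\Mm$ behaves as follows.
\begin{itemize}
\item An uncontrollable action is enabled iff the view of the event that
it would create is in $K$.
\item The choice $o_{c,\delta}$ is enabled iff the last action of $p_c$
was $a_c$. In this situation we say that $p_c$ is \emph{waiting}.
\item A process is in a terminal state unless it is waiting or its last
action was $\err$.
\end{itemize}
To construct the plant, take the automaton given by (Z) for $K$, and let
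each process also remember its last action. Then delete the transitions
excluded by the first two rules. The specification is the termination
condition for these terminal states.

By the definition of $K$, a waiting process can move only by a choice,
and a process that took part in $\err$ cannot move again.

\subsection{Proof of Theorem~\ref{thm:main}(2)}

The theorem follows from the next two lemmas, since every correct
controller defines a correct strategy.

\begin{lemma}
If $\Mm$ halts, then $\Aa_\Mm$ has a correct controller.
\end{lemma}

\begin{proof}
Take $\lambda$ from Lemma~\ref{lem:tests}, with all running nodes in the
first $m$ rows. When $p_c$ is waiting, its view is in $K$. By $(*)$, the
occurrences of the actions $a_b$, $b\in\ZZ_n$, in this view form a node
$e$. Let the strategy $\sigma$ allow only $o_{c,\lambda(e)}$.

If $\err$ occurred in a $\sigma$-run, its view would be $\kappa(x)\zeta$
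for a failing test $x$ that agrees with $\lambda$. There is no such
test. Moreover a waiting process always has an allowed choice. So every
finite maximal $\sigma$-run ends in terminal states.

It remains to bound the size of $\sigma$-runs. The view of an
uncontrollable event is a prefix of $\kappa(x)$ or $\kappa(x)\zeta$, for
some test $x$. Suppose that it contains $j\ge1$ occurrences of $a_c$.
Then it meets at most $j+1$ codes of the letter $c$, and it contains the
choices of the first $j-1$ codes. These choices follow $\lambda$, and
all but at most two of them are running. The corresponding nodes have
distinct heights, so $j-1\le m+2$. Thus the views of uncontrollable
events have bounded size. Each choice directly follows such an event on
its process, so all $\sigma$-runs have bounded size.

Hence $\sigma$ is correct, and only finitely many of its decisions
matter. Finite sets are regular, so (Z) gives a controller with the same
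runs.
\end{proof}

\begin{lemma}
If $\Aa_\Mm$ has a correct strategy, then $\Mm$ halts.
\end{lemma}

\begin{proof}
Let $\sigma$ be correct. We define a labeling $\lambda$ row by row. Let
$e$ be a node with letter $c$. If the view of some event strictly below
its top is not running, let $\lambda(e)$ be arbitrary.

Otherwise attach to these events their labels, and let $v_e$ be the view
of the last $a_c$ in the code of $e$. It does not depend on the
transition attached to the top. We have $v_e\in K$, because of the tests
of the first form for $e$. All choices in $v_e$ are allowed by $\sigma$,
by induction and $(*)$. So $v_e$ is a $\sigma$-run after which $p_c$ is
waiting. If $\sigma$ allowed no choice $o_{c,\delta}$ there, $p_c$ would
be waiting forever in every maximal extension of this run. So $\sigma$
allows some $o_{c,\delta}$, and we put $\lambda(e)=\delta$.

Let $x$ be a test that agrees with $\lambda$. All predecessors of its
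events are running, so all its labels were obtained from $\sigma$ as
just described. By $(*)$, $\kappa(x)$ is a $\sigma$-run. If $x$ were
failing, $\kappa(x)\zeta$ would be a $\sigma$-run too, and it would
leave a process in a non-terminal state forever. Hence $\lambda$ agrees
with no failing test.

Suppose that $\Mm$ does not halt. By Lemma~\ref{lem:tests} all nodes are
running. So arbitrarily long tests agree with $\lambda$, and there are
arbitrarily long $\sigma$-runs. K\H{o}nig's lemma gives an infinite
$\sigma$-run. Any maximal run that extends it violates the termination
condition, a contradiction.
\end{proof}

\section{Conclusion}

Weak chordality of the dependence graph is the exact border of
decidability for the control of Zielonka automata. The border is the
same for termination as for arbitrary MSO specifications, and the same
for finite-state controllers as for arbitrary strategies with causal
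memory. For binary communication, the acyclicity assumption
of~\cite{MW14} can be relaxed to $2$-connected components of at most
four processes, and no further.

We have not tried to optimize the algorithm. The problem is
non-elementary already for acyclic architectures~\cite{GGMW13}. For
tree-like architectures, the height of the tower of exponentials is
bounded by the depth of the tree~\cite{LMP26}, and it would be
interesting to find the corresponding parameter of weakly chordal
graphs. Our classification also does not address action-based
control~\cite{GLZ04}, where the participants of a shared action pool
their knowledge before deciding whether to allow it.

\end{document}
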